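\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,wasysym}

\def\tr{\operatorname{tr}}
\def\sgn{\operatorname{sgn}}
\def\E{\mathbb{E}}
\def\H{\mathcal{H}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\one{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\hbox to \textwidth{\normalsize 16R+05E\hfill}\vspace{1ex}
Words that are not $n$-divisible and central polynomials of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1991 E.~Formanek conjectured that, in characteristic zero, the least degree of a central polynomial for the algebra $M_n$ of $n\times n$ matrices is $(n^2+3n-2)/2$. The best general construction has degree $(n-1)^2+4$.

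We prove that central polynomials exist in degree
$$\left(\tfrac14+o(1)\right)n^2 .$$
So the conjecture fails for every sufficiently large $n$. This is deduced from a result on multilinear words. Let $\xi_n(k)$ count the multilinear words in $k$ letters that are not $n$-divisible, and let $c_m(M_n)$ be the $m$-th codimension of $M_n$. Suppose that $n\to\infty$ and $m/n^2\to\alpha$. Then
$$c_m(M_n)\sim m!\quad\text{if }\alpha<\tfrac14,\qquad
c_m(M_n)\sim\xi_{n+1}(m+1)\quad\text{if }\alpha>\tfrac14 .$$
In the second range the ordinary polynomials fill almost the whole space of multilinear trace polynomials. The proof uses the Plancherel growth of Young diagrams and the distribution of short cycles in a random permutation.
\end{abstract}

\noindent{\bf Keywords:} central polynomial, Formanek's conjecture, $n$-divisible word, codimension, trace identity, Plancherel measure.

\section{Introduction}

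\subsection{Central polynomials}

All fields in this paper have characteristic zero.

\begin{definition}
A polynomial in noncommuting variables, without constant term, is \emph{central} for $M_n$ if all its values on $M_n$ are scalar matrices and not all of them are zero. The least degree of such a polynomial is denoted by $\mu(n)$.
\end{definition}

Answering a question of I.~Kaplansky, E.~Formanek \cite{F72} and Yu.~P.~Razmyslov \cite{R73} proved that central polynomials exist for all $n$. They have since become a basic tool in the structure theory of PI-rings. The value of $\mu(n)$ is known only for $n\leqslant3$.

\begin{conjecture}[Formanek \cite{F91}]\label{conj}
$\mu(n)=(n^2+3n-2)/2$.
\end{conjecture}

\subsection{$n$-divisibility and codimensions}

A word is \emph{$n$-divisible} if it has the form $vu_1\cdots u_n$ with $u_1\succ\dots\succ u_n$ in the lexicographic order. For a multilinear word this says that some $n$ of its letters occur in decreasing order. Let $\xi_n(k)$ be the number of multilinear words in $k$ given letters that are not $n$-divisible. V.~N.~Latyshev \cite{L72} derived the bound $\xi_n(k)\leqslant(n-1)^{2k}$ from Dilworth's theorem. A.~Ya.~Belov and M.~I.~Kharitonov \cite{BK} carried his method over to arbitrary words and obtained a subexponential bound in Shirshov's height theorem. They also singled out the multilinear case as a subject for further study, noting its connection with the codimensions of generic matrices. That connection is our starting point.

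The \emph{codimension} $c_m(M_n)$ is the dimension of the space of multilinear polynomials in $m$ variables modulo the identities of $M_n$. If traces are allowed as coefficients, the dimension becomes exactly $\xi_{n+1}(m+1)$; see Section~\ref{s:traces}. Therefore
$$c_m(M_n)\leqslant\min\{m!,\ \xi_{n+1}(m+1)\}.$$
A.~Regev \cite{Re84} proved that $c_m(M_n)\sim\xi_{n+1}(m+1)$ when $n$ is fixed and $m\to\infty$. To obtain bounds on degrees one needs to let $n$ grow, with $m$ of order $n^2$.

\subsection{Estimates of the degree}

Formanek's original polynomial has degree $n^2$, and Razmyslov's has degree $3n^2-1$. V.~Drensky and A.~Kasparian found a central polynomial of degree $8$ for $n=3$ \cite{DK85}. Drensky and G.~M.~Piacentini Cattaneo found one of degree $13$ for $n=4$ \cite{DP}. Both numbers agree with Conjecture~\ref{conj}. The best general estimate that we know of is Drensky's \cite{D95}:
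$$\mu(n)\leqslant(n-1)^2+4\qquad(n\geqslant3).$$
For recent work on the conjecture see \cite{DK26}.

\subsection{Results}

The {\bf main result} is the following.

\begin{theorem}\label{t:central}
For every $\varepsilon>0$ and all sufficiently large $n$, the algebra $M_n$ has a multilinear central polynomial with integer coefficients and of degree at most $(\frac14+\varepsilon)n^2$.
\end{theorem}

\begin{corollary}
Conjecture~\ref{conj} is false for all sufficiently large $n$.
\end{corollary}

Theorem~\ref{t:central} rests on our second result.

\begin{theorem}\label{t:codim}
Let $n\to\infty$ and $m/n^2\to\alpha$, where $0<\alpha<\infty$.

a) If $\alpha<1/4$, then $c_m(M_n)\sim m!$.

b) If $\alpha>1/4$, then $c_m(M_n)\sim\xi_{n+1}(m+1)$.
\end{theorem}

Part a) is a quick consequence of known facts. Almost all of the paper is occupied by part b).

\subsection{On lower bounds}

If $f$ is central, then $[f,y]$ is an identity of $M_n$. Hence $\mu(n)\geqslant2n-1$. We know of no superlinear lower bound.

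It is natural to compare $\mu(n)$ with the nilpotency index of algebras satisfying $x^n=0$. This index is at least $n(n+1)/2$, by E.~N.~Kuzmin \cite{Ku}, and at most $n^2$, by Razmyslov \cite{R74}. Kuzmin's number differs from Formanek's only by $n-1$. Theorem~\ref{t:central} shows that the two invariants in fact differ in the leading term.

\section{Estimates for diagrams with at most $n$ rows}

\subsection{Plan of the proof of Theorem~\ref{t:codim}}

Put $N=m+1$. We have to show that few functions on $S_N$ both vanish on all $N$-cycles and have spectrum confined to diagrams with at most $n$ rows.

Lemmas~\ref{l:ratio} and~\ref{l:shape} show that, for $\alpha>1/4$, a box added to a typical such diagram stays in the first $n$ rows with probability tending to some $\theta<1$. In Section~\ref{s:cycles} we use this to replace the indicator of the $N$-cycles by the indicator of the permutations without short cycles. The main lemma (Lemma~\ref{l:main}) describes the functions that vanish on all permutations having a cycle from a prescribed family.

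In Section~\ref{s:end} we choose the family at random, with density governed by a parameter $z$. The absence of short cycles corresponds to $z=1$. Because $\theta<1$, the parameter can be increased beyond $1$. A quantity that is monotone and analytic in $z$ then vanishes on an interval, and hence identically.

\subsection{Traces and functions on the symmetric group}\label{s:traces}

The conditions for a multilinear polynomial to vanish on $M_n$, or to take scalar values, are linear equations with integer coefficients. We may therefore work over $\mathbb R$.

\begin{notation}
Let $\H$ be the space of real functions on $S_N$, with orthonormal basis $\delta_\sigma$. A function $w$ also denotes the operator of multiplication by $w$. Let $C$ be the set of $N$-cycles. For a Young diagram $\lambda$, let $\chi_\lambda$ be the irreducible character and $d_\lambda$ its degree.
\end{notation}

For a set $\Sigma$ of diagrams with $N$ boxes, let $P_\Sigma$ be the orthogonal projector onto the span of the matrix coefficients of the representations in $\Sigma$. Its rank is $\sum_{\lambda\in\Sigma}d_\lambda^2$. Its $(\sigma,\tau)$ entry is $\kappa_\Sigma(\sigma^{-1}\tau)$, where
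$$\kappa_\Sigma=\frac1{N!}\sum_{\lambda\in\Sigma}d_\lambda\chi_\lambda .$$
Let $Y_N$ be the set of diagrams with $N$ boxes and at most $n$ rows. Put $P=P_{Y_N}$, and let $t_N$ be the rank of $P$. By Schensted's theorem \cite{Sch}, $t_N=\xi_{n+1}(N)$.

To a permutation $\sigma$ associate the form $\tr_\sigma(x_1,\dots,x_N)$, the product of the traces $\tr(x_{i_1}\cdots x_{i_k})$ over the cycles $(i_1\dots i_k)$ of $\sigma$.

\medskip
\noindent{\bf Theorem of Razmyslov and Procesi} (\cite{R74}, \cite{P76}).
{\it The form $\sum_\sigma f(\sigma)\tr_\sigma$ vanishes on $M_n$ if and only if $Pf=0$.}
\medskip

We thus identify the space of multilinear trace forms on $M_n$ with $P\H$, so that $\tr_\sigma$ corresponds to $P\delta_\sigma$. A polynomial $f(x_1,\dots,x_m)$ vanishes on $M_n$ exactly when $\tr(fx_N)$ does. Hence $c_m(M_n)$ is the dimension of the span of the $P\delta_\sigma$ with $\sigma\in C$. Taking the orthogonal complement gives
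\begin{equation}\label{e:defect}
t_N-c_m(M_n)=\dim\{\psi\in P\H:\ \psi|_C=0\}.
\end{equation}

Let $L_N$ be the length of the longest decreasing subsequence of a uniformly random permutation in $S_N$. Then $t_N/N!=\mathbb P(L_N\leqslant n)$. We use two known results. First, $L_N/\sqrt N\to2$ in probability \cite{LS,VK77}. Second, if $N/n^2\to\alpha>1/4$, then
\begin{equation}\label{e:ldp}
\frac1{n^2}\log\frac{t_N}{N!}\to-I(\alpha),\qquad
I(\alpha)=\left(2\alpha+\tfrac12\right)\log\left(2\alpha+\tfrac12\right)-\alpha\log4\alpha-\alpha+\tfrac14 .
\end{equation}
This is the lower tail theorem of J.-D.~Deuschel and O.~Zeitouni \cite{DZ}, based on \cite{LS}, written in the variable $\alpha$.

\medskip
\noindent{\bf Proof of Theorem~\ref{t:codim} a).}
$\RHD$ The multilinear identities of degree $m$ correspond to the functions $f$ supported on $C$ with $Pf=0$. The positive semidefinite operator $\one_C(1-P)\one_C$ fixes these functions. So their dimension is at most its trace, which is $m!\,(1-t_N/N!)$. For $\alpha<1/4$ we have $t_N/N!\to1$. $\LHD$

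\subsection{The growth process on diagrams}

From now on $n\to\infty$ and $N/n^2\to\alpha>1/4$. This assumption is preserved when $N$ is changed by a constant. Put
$$\theta=e^{-I'(\alpha)}=\frac{16\alpha}{(1+4\alpha)^2},\qquad 0<\theta<1 .$$

\begin{lemma}\label{l:ratio}
$t_{N+1}/t_N\sim\theta N$.
\end{lemma}

$\RHD$ By Schur--Weyl duality, $t_N=\int_{U(n)}|\tr U|^{2N}dU$ (cf.\ \cite{Ra}). So $\log t_N$ is convex in $N$. Take a small $\eta>0$ and put $j=\lfloor\eta n^2\rfloor$. Then
$$\frac{\log t_N-\log t_{N-j}}j\leqslant\log\frac{t_{N+1}}{t_N}\leqslant\frac{\log t_{N+j}-\log t_N}j .$$
By \eqref{e:ldp}, the right side is at most $\log(N+j)-(I(\alpha+\eta)-I(\alpha))/\eta+o(1)$. The left side is at least $\log(N-j)-(I(\alpha)-I(\alpha-\eta))/\eta+o(1)$. Let $\eta\to0$. $\LHD$

\medskip
The \emph{Plancherel growth process} passes from a diagram $\lambda$ with $N$ boxes to a diagram $\nu\supset\lambda$ with $N+1$ boxes with probability $d_\nu/((N+1)d_\lambda)$. Let $\lambda\in Y_N$ and $h_i=\lambda_i+n-i+1$ for $1\leqslant i\leqslant n$. By the Frobenius formula for $d_\lambda$, the new box goes to row $i$ with probability
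$$p_i(\lambda)=\frac1{h_i}\prod_{j\ne i}\Big(1+\frac1{h_i-h_j}\Big).$$
As in S.~V.~Kerov's theory of transition measures \cite{Ke}, these numbers are residues:
\begin{equation}\label{e:frac}
\frac1z\prod_{i=1}^n\Big(1+\frac1{z-h_i}\Big)=\frac{q(\lambda)}z+\sum_{i=1}^n\frac{p_i(\lambda)}{z-h_i},
\qquad q(\lambda)=\prod_{i=1}^n\Big(1-\frac1{h_i}\Big).
\end{equation}
The residues sum to $1$, so $q(\lambda)$ is the probability that the box goes to row $n+1$. Adding a box to one of the first $n$ rows does not decrease $q$.

Let $r_k(\lambda)$ be the probability that, after $k$ steps from $\lambda$, the diagram still has at most $n$ rows. In particular $r_1=1-q$.

\begin{lemma}\label{l:shape}
Choose $\lambda\in Y_N$ with probability $d_\lambda^2/t_N$. Then $r_1(\lambda)\to\theta$ and $r_2(\lambda)\to\theta^2$ in probability. Moreover, with probability tending to $1$,
\begin{equation}\label{e:typical}
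q(\lambda)\geqslant(1-\theta)/2,\qquad\lambda_n\geqslant N^{1/5},\qquad\lambda_1>n .
\end{equation}
\end{lemma}

$\RHD$ We begin with an argument of A.~M.~Vershik and S.~V.~Kerov \cite{VK85}. Write $\lambda+e_i$ for the result of adding a box to row $i\leqslant n$. Since $t_{N+1}\leqslant(N+1)t_N$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:flow}
\E\,p_i=\frac{\sum_\lambda d_\lambda d_{\lambda+e_i}}{(N+1)t_N}\leqslant\frac{\sqrt{t_Nt_{N+1}}}{(N+1)t_N}\leqslant N^{-1/2}.
\end{equation}
Put $\Delta=\prod_i(1-1/(h_i+1))-q(\lambda)$. Setting $z=-1$ in \eqref{e:frac} gives $\Delta=\sum_ip_i/(h_i+1)$. As $h_i\geqslant n-i+1$, we obtain
$$\E\,\Delta=O(N^{-1/2}\log n).$$

Adding one box to the first $n$ rows increases $q$ by at most $\Delta$. Hence $0\leqslant r_1^2-r_2\leqslant\Delta$. By the branching rule and Lemma~\ref{l:ratio},
$$\E\,r_k=\frac{N!\,t_{N+k}}{(N+k)!\,t_N}\to\theta^k .$$
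So the variance of $r_1$ tends to zero. This proves the statements about $r_1$, $r_2$ and $q$.

Comparing the factors with $i=n$ shows that $\Delta\geqslant q(\lambda)/h_n^2$. Markov's inequality now gives the statement about $\lambda_n=h_n-1$.

Finally, the set of $\lambda\in Y_N$ with $\lambda_1\leqslant n$ is stable under transposition $\lambda\mapsto\lambda'$, and on this set $q(\lambda)\leqslant p_1(\lambda')$. By \eqref{e:flow}, $\E(q\cdot\one_{\lambda_1\leqslant n})\leqslant N^{-1/2}$. Since $q\to1-\theta>0$, the probability of the set tends to zero. $\LHD$

\begin{notation}
Let $\Sigma_0$ be the set of $\lambda\in Y_N$ satisfying \eqref{e:typical}, and put $Q=P_{\Sigma_0}$. The rank of $Q$ is $(1-o(1))t_N$.
\end{notation}

\section{Estimates on the occurrence of short cycles}\label{s:cycles}

\subsection{A scalar product on functions}

Let $R$ be either $P$ or $Q$. Let $t$ be its rank and $\kappa$ the corresponding function $\kappa_\Sigma$. Since $\sum_g\kappa(g)^2=t/N!$, the formula $\pi_R(g)=N!\,\kappa(g)^2/t$ defines a probability measure on $S_N$. It is invariant under conjugation. For functions $w,w'$ put
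\begin{equation}\label{e:two}
\langle w,w'\rangle_R=\frac1t\tr(RwRw')=\E_{g\sim\pi_R}\,\E_\sigma\,w(\sigma)w'(\sigma g),
\end{equation}
where $\sigma$ is uniform in $S_N$. Thus $t\|w\|_R^2=\|RwR\|_{HS}^2$, where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. Let $F(g)$ be the set of fixed points of $g$.

\begin{lemma}\label{l:fix}
a) Under both $\pi_P$ and $\pi_Q$, $|F(g)|/N\to\theta$ in probability.

b) Put $\beta=(1-\theta)/3$. For large $N$ and $1\leqslant k\leqslant\log^2N$,
$$\pi_Q\big(N-|F(g)|\leqslant N/(2k)\big)\leqslant2(1-\beta)^k .$$
\end{lemma}

$\RHD$ Let $R=P_\Sigma$. For a diagram $\nu$ with $N-k$ boxes, let $r(\nu)$ be the probability that $k$ steps of the growth process lead from $\nu$ into $\Sigma$. By the branching rule, the restriction of $\kappa_\Sigma$ to $S_{N-k}$ is $\frac1{(N-k)!}\sum_\nu r(\nu)d_\nu\chi_\nu$. Therefore the probability that $g$ fixes $k$ given letters is
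\begin{equation}\label{e:fixk}
\pi_R(S_{N-k})=\frac{\sum_\nu d_\nu^2\,r(\nu)^2}{\sum_\nu d_\nu^2\,r(\nu)} .
\end{equation}

For $R=P$ and $k=1,2$, this tends to $\theta^k$ by Lemma~\ref{l:shape}. This proves a) for $\pi_P$. The functions $\kappa$ for $P$ and for $Q$ differ by $o(1)$ in relative $\ell^2$-norm. So the two measures differ by $o(1)$ in total variation, and a) holds for $\pi_Q$ too.

Let $R=Q$ and $r(\nu)>0$. Then $\nu$ is obtained by deleting $k$ boxes from a diagram satisfying \eqref{e:typical}. Each deletion multiplies $q$ by a factor $1-(h_i-1)^{-2}=1-O(N^{-2/5})$. Hence $q(\nu)\geqslant\beta$. By the monotonicity of $q$ we get $r(\nu)\leqslant(1-\beta)^k$, so \eqref{e:fixk} is at most $(1-\beta)^k$. A permutation moving at most $N/(2k)$ letters fixes $k$ randomly chosen distinct letters with probability at least $1/2$. This gives b). $\LHD$

\subsection{The short cycles of $\sigma$ and $\sigma g$}

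\begin{notation}
Fix an integer $K$. Let $\C$ be the set of cycles of length at most $K$ on the letters $1,\dots,N$, including those of length $1$. Write $|\gamma|$ for the length of $\gamma$, and put $s_K=1+\frac12+\dots+\frac1K$. For $a\colon\C\to\mathbb R$ put
$$w_a(\sigma)=\prod_{\gamma\in\C,\ \gamma\text{ a cycle of }\sigma}(1-a_\gamma).$$
\end{notation}

There are $(1+o(1))N^k/k$ cycles of length $k$. The next lemma is a version, for a pair of permutations, of the classical Poisson law for short cycles.

\begin{lemma}\label{l:poisson}
Fix $K$ and $M$, and let $R$ be $P$ or $Q$. Uniformly in $a,b\colon\C\to[-M,M]$,
\begin{align}
\langle w_a,w_b\rangle_R&=\exp\Big(\sum_{\gamma\in\C}\big(\theta^{|\gamma|}a_\gamma b_\gamma-a_\gamma-b_\gamma\big)N^{-|\gamma|}\Big)+o(1),\label{e:p1}\\
\langle N\one_C,w_b\rangle_R&=\exp\Big(-\sum_{\gamma\in\C}\big(1-\theta^{|\gamma|}\big)b_\gamma N^{-|\gamma|}\Big)+o(1).\label{e:p2}
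\end{align}
\end{lemma}

$\RHD$ Fix $g$ and put $F=F(g)$. Write $\gamma\subset F$ if all letters of $\gamma$ lie in $F$. We first prove that, uniformly in $g,a,b$,
\begin{align}
\E_\sigma\,w_a(\sigma)w_b(\sigma g)&=\exp\Big(\sum_{\gamma\subset F}\frac{a_\gamma b_\gamma}{N^{|\gamma|}}-\sum_\gamma\frac{a_\gamma+b_\gamma}{N^{|\gamma|}}\Big)+o(1),\label{e:p3}\\
\E_{\sigma\in C}\,w_b(\sigma g)&=\exp\Big(-\sum_{\gamma\not\subset F}\frac{b_\gamma}{N^{|\gamma|}}\Big)+o(1).\label{e:p4}
\end{align}

\emph{Truncation.} Expand $w_a(\sigma)$ as the sum of $\prod_{\gamma\in\Gamma}(-a_\gamma)$ over all sets $\Gamma\subset\C$ of cycles of $\sigma$. Whether $\sigma$ is uniform in $S_N$ or in $C$, it takes prescribed values at $u$ letters with probability at most $(u+1)(N-u)!/N!$. So the number $X$ of cycles from $\C$ in $\sigma$, or in $\sigma g$, satisfies $\E\binom Xj\leqslant(Kj+1)s_K^j/j!$. Thus $\E\,y^X$ is bounded for each $y\geqslant1$. The terms with more than $J$ cycles sum to at most $(1+M)^X\one_{X>J}$ in absolute value. The $L^2$-norm of this function tends to zero uniformly as $J\to\infty$. The exponential series on the right also converge uniformly. It is therefore enough to compare the terms with bounded numbers of cycles.

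\emph{Proof of \eqref{e:p3}.} Let $\Gamma$ and $\Gamma'$ be sets of disjoint cycles from $\C$. To require that $\Gamma$ occurs in $\sigma$ and $\Gamma'$ occurs in $\sigma g$ is to prescribe for $\sigma$ the arrows
$$x\mapsto\gamma(x)\quad(x\in\gamma\in\Gamma),\qquad g(y)\mapsto\gamma'(y)\quad(y\in\gamma'\in\Gamma').$$
If they are compatible and $u$ of them are distinct, the event has probability $(1+o(1))N^{-u}$. The $u$ starting points of the arrows determine $(\Gamma,\Gamma')$ up to a bounded number of choices.

Suppose that $\gamma$ and $\gamma'$ share an arrow, which ends at $y$. Then both $y$ and $g(y)$ are starting points. There are $O(N^{u-1})$ pairs $(\Gamma,\Gamma')$ in which this happens with $g(y)\ne y$, and they contribute $O(1/N)$. If $g(y)=y$, the next arrow is shared as well, and we repeat the argument. So, up to $O(1/N)$, shared arrows come only from common cycles $\gamma=\gamma'\subset F$.

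The remaining pairs are $\Gamma=\Gamma_0\cup\Gamma_1$ and $\Gamma'=\Gamma_0\cup\Gamma_2$, where the cycles of $\Gamma_0$ lie in $F$ and no other arrows are shared. Here $u$ is the total length of the cycles in $\Gamma_0$, $\Gamma_1$ and $\Gamma_2$. Dropping all requirements of disjointness and compatibility changes the sum by $O(1/N)$. What results is the expansion of the right side of \eqref{e:p3}.

\emph{Proof of \eqref{e:p4}.} Let $u$ be the total length of $\Gamma'$. If some cycle of $\Gamma'$ lies in $F$, its arrows close up into a cycle of $\sigma$, which is impossible for $\sigma\in C$. Otherwise the arrows can close up only if $g(y)=y'$ for two distinct letters of $\Gamma'$. This concerns $O(N^{u-1})$ sets $\Gamma'$. For all other sets the probability is $(1+o(1))N^{-u}$, and \eqref{e:p4} follows.

\emph{Averaging over $g$.} Conditionally on its size, $F$ is a uniformly random subset. For bounded coefficients $c_\gamma$, the sum $\sum_{\gamma\subset F}c_\gamma N^{-|\gamma|}$ has conditional variance $O(1/N)$, since only $O(N^{k+l-1})$ pairs of cycles of lengths $k,l$ intersect. By Lemma~\ref{l:fix} a), this sum equals $\sum_\gamma c_\gamma\theta^{|\gamma|}N^{-|\gamma|}+o(1)$ in probability. All the exponents are bounded, and $N\one_C$ is the density of the uniform measure on $C$. So \eqref{e:two} gives the lemma. $\LHD$

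\subsection{Long cycles}

\begin{lemma}\label{l:long}
$\|N\one_C\|_Q^2\to1/(1-\theta)$.
\end{lemma}

$\RHD$ Let $\chi_k$ be the character of the $k$-th exterior power of the standard $(N-1)$-dimensional representation. These characters are irreducible and distinct. If $g$ has cycle lengths $\ell_i$, then
$$\sum_{k=0}^{N-1}\chi_k(g)y^k=\frac1{1+y}\prod_i\big(1-(-y)^{\ell_i}\big).$$
Letting $y\to-1$ gives $N\one_C=\sum_k(-1)^k\chi_k$. The orthogonality relations and the beta integral now give a classical formula (cf.\ \cite{Bo}):
$$N^2\,\E_\sigma\one_C(\sigma)\one_C(\sigma g)=\sum_k\frac{\chi_k(g)}{\binom{N-1}k}=N\int_0^1\prod_i\big((1-x)^{\ell_i}-(-x)^{\ell_i}\big)\,dx .$$
The substitution $x\mapsto1-x$ multiplies the integrand by $\sgn g$. So this expression is $(1+\sgn g)G(g)$, where $G(g)$ is $N$ times the integral over $[0,\frac12]$.

Fixed points contribute the factor $1$. For $\ell\geqslant2$ and $0\leqslant x\leqslant\frac12$,
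$$(1-x)^\ell+x^\ell\leqslant\big((1-x)^2+x^2\big)^{\ell/2}\leqslant e^{-x\ell/2}.$$
Put $v=N-|F(g)|$. It follows that $|G(g)|\leqslant\min\{N,2N/v\}$. If $v/N\to1-\theta$, then at $x=y/N$ the integrand tends to $e^{-(1-\theta)y}$. By dominated convergence, $G(g)\to1/(1-\theta)$.

Thus $G\to1/(1-\theta)$ in probability under $\pi_Q$. By Lemma~\ref{l:fix} b), $\pi_Q(|G|\geqslant4k)\leqslant2(1-\beta)^k$ for $k\leqslant\log^2N$. Together with $|G|\leqslant N$, this bounds $\E\,G^2$. So the convergence also holds in $L^1$.

It remains to observe that the mean of $\sgn g$ under $\pi_Q$ is zero. Indeed, it is proportional to $\sum d_\lambda^2$, taken over the diagrams with both $\lambda$ and $\lambda'$ in $\Sigma_0$. There are none, because $\lambda_1>n$ on $\Sigma_0$. $\LHD$

\begin{corollary}\label{c:short}
Let $U_K$ be $e^{s_K}$ times the indicator of the permutations with no cycle of length at most $K$. Then
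$$\lim_{n\to\infty}\|N\one_C-U_K\|_Q=\varepsilon_K,\qquad\text{where }\varepsilon_K\to0\text{ as }K\to\infty .$$
\end{corollary}

$\RHD$ By Lemma~\ref{l:poisson} with $a=b=1$, both $\|U_K\|_Q^2$ and $\langle N\one_C,U_K\rangle_Q$ tend to $\exp\sum_{k\leqslant K}\theta^k/k$. By Lemma~\ref{l:long}, $\varepsilon_K^2=(1-\theta)^{-1}-\exp\sum_{k\leqslant K}\theta^k/k$. $\LHD$

\section{Functions avoiding a family of cycles}

\begin{notation}
For a family $\A\subset\C$, let $V(\A)$ be the space of those $\psi\in P\H$ that vanish at every permutation having a cycle from $\A$. Let $\Pi_\A$ be the orthogonal projector onto $V(\A)$. Put
$$\Lambda(\A)=\sum_{\gamma\in\A}(\theta N)^{-|\gamma|},\qquad
w_\A(\sigma)=\prod_{\gamma\in\A,\ \gamma\text{ a cycle of }\sigma}\big(1-\theta^{-|\gamma|}\big).$$
\end{notation}

The function $w_\A$ can take negative values. Nevertheless the operator $Pw_\A P$ is close to a projector.

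\begin{lemma}[Main]\label{l:main}
For fixed $K$, uniformly in $\A\subset\C$,
$$\dim V(\A)=\big(e^{-\Lambda(\A)}+o(1)\big)t_N,\qquad\|Pw_\A P-\Pi_\A\|_{HS}^2=o(t_N).$$
\end{lemma}

$\RHD$ We have $w_\A=1$ on the support of every $\psi\in V(\A)$. So the symmetric operator $Pw_\A P$ is the identity on $V(\A)$ and preserves its orthogonal complement. Apply \eqref{e:p1} with $a_\gamma=b_\gamma=\theta^{-|\gamma|}$ for $\gamma\in\A$, and with $a_\gamma=b_\gamma=0$ otherwise. This gives
\begin{equation}\label{e:pyth}
\dim V(\A)+\|Pw_\A P-\Pi_\A\|_{HS}^2=\|Pw_\A P\|_{HS}^2=\big(e^{-\Lambda(\A)}+o(1)\big)t_N .
\end{equation}
In particular we have the upper bound for $\dim V(\A)$. Both assertions will follow from a matching lower bound. To obtain it we impose the conditions one at a time, as in R.~Fr\"oberg's inequality for Hilbert series \cite{Fr}.

List the cycles of $\A$ as $\gamma_1,\gamma_2,\dots$. Put $\A_j=\{\gamma_1,\dots,\gamma_j\}$ and $\Lambda_j=\Lambda(\A_j)$. Let $k=|\gamma_j|$. The permutations having $\gamma_j$ as a cycle are the products $\gamma_j\tau$, where $\tau$ permutes the other $N-k$ letters. Send $\psi\in V(\A_{j-1})$ to the function $\tau\mapsto\psi(\gamma_j\tau)$ on $S_{N-k}$. The kernel of this linear map is $V(\A_j)$.

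By the branching rule, the image consists of combinations of matrix coefficients for diagrams with at most $n$ rows. These functions vanish at permutations having a cycle from $\A'$, where $\A'$ consists of the cycles of $\A_{j-1}$ disjoint from $\gamma_j$. So the image lies in the space $V(\A')$ formed for $S_{N-k}$. For that space the parameter $\Lambda$ is $\Lambda_{j-1}+O(1/N)$. The upper bound from \eqref{e:pyth}, applied with $N-k$ letters, and Lemma~\ref{l:ratio} yield
\begin{align*}
\dim V(\A_{j-1})-\dim V(\A_j)&\leqslant\big(e^{-\Lambda_{j-1}}+o(1)\big)t_{N-k}\\
&=\big(e^{-\Lambda_{j-1}}+o(1)\big)(\Lambda_j-\Lambda_{j-1})\,t_N ,
\end{align*}
uniformly in $j$ and $\A$. The numbers $\Lambda(\A)$ are bounded, and $\Lambda_j-\Lambda_{j-1}=O(1/N)$. Summing over $j$, we obtain
$$t_N-\dim V(\A)\leqslant\Big(\int_0^{\Lambda(\A)}e^{-x}dx+o(1)\Big)t_N .$$
This is the required lower bound. $\LHD$

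\section{Proofs of Theorem~\ref{t:codim} and of the main Theorem~\ref{t:central}}\label{s:end}

\subsection{Completion of the proof of Theorem~\ref{t:codim}}

Put $D=\{\psi\in Q\H:\psi|_C=0\}$. The codimension of $Q\H$ in $P\H$ is $o(t_N)$. By \eqref{e:defect} it is therefore enough to prove that $\dim D=o(t_N)$. Passing to a subsequence, assume that $\dim D/t_N\to\delta$. We shall show that $\delta=0$.

Let $\Pi$ be the orthogonal projector onto $D$, and put $L(w)=\tr(\Pi w)/t_N$. The functional $L$ is nonnegative on nonnegative functions, and
$$L(1)\to\delta,\qquad L(\one_C)=0,\qquad|L(w)|\leqslant\|w\|_Q .$$
The last relation is the Cauchy--Schwarz inequality for $\Pi$ and $QwQ$.

Fix $J$. For $K>J$ define
$$a_\gamma(z)=\begin{cases}z,&|\gamma|\leqslant J,\\1,&J<|\gamma|\leqslant K,\end{cases}
\qquad W_z=e^{s_K-s_J}w_{a(z)},\qquad\Psi_{N,K}(z)=L(W_z).$$
Then $\Psi_{N,K}$ is a polynomial in $1-z$ with nonnegative coefficients. For real $z$, formula \eqref{e:p1} gives
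\begin{equation}\label{e:norm}
\lim_{n\to\infty}\|W_z\|_Q^2=\exp\Big(-2zs_J+z^2\sum_{k\leqslant J}\frac{\theta^k}k+\sum_{J<k\leqslant K}\frac{\theta^k}k\Big).
\end{equation}
The right side is bounded independently of $K$. On the complex disc $|1-z|\leqslant y$ we have $|\Psi_{N,K}(z)|\leqslant L(W_{1-y})\leqslant\|W_{1-y}\|_Q$. By Montel's theorem and a diagonal argument, we may assume that $\Psi_{N,K}\to\Psi_K$ for every $K$, where $\Psi_K$ is entire. We may also assume that $\Psi_K$ tends to an entire function $\Psi$ along a subsequence of values of $K$.

\begin{lemma}\label{l:mono}
For $1\leqslant z\leqslant1/\theta$ we have $0\leqslant\Psi_K(z)\leqslant\Psi_K(1)$.
\end{lemma}

$\RHD$ Take independent random variables $u_\gamma$, $\gamma\in\C$, uniform on $[0,1]$. Let $\A_z$ consist of the cycles with $u_\gamma\leqslant a_\gamma(z)\theta^{|\gamma|}$. Since $z\leqslant1/\theta$, all these thresholds lie in $[0,1]$. Hence $\E\,w_{\A_z}=w_{a(z)}$. As $D\subset P\H$, Lemma~\ref{l:main} gives
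$$L(w_{a(z)})=\frac1{t_N}\,\E\tr\big(\Pi\,Pw_{\A_z}P\big)=\frac1{t_N}\,\E\tr\big(\Pi\,\Pi_{\A_z}\big)+o(1).$$
The last trace is nonnegative. It does not increase with $z$, because $\A_z$ grows and so $V(\A_z)$ shrinks. Multiply by $e^{s_K-s_J}$ and let $n\to\infty$. $\LHD$

\medskip
Now $W_1=e^{-s_J}U_K$ and $L(N\one_C)=0$. Corollary~\ref{c:short} therefore gives $\Psi_K(1)\leqslant\varepsilon_K$. By Lemma~\ref{l:mono}, $\Psi$ vanishes on $[1,1/\theta]$. This interval has positive length, so $\Psi$ is identically zero. In particular $\Psi(0)=0$.

On the other hand, $\langle W_0,1\rangle_Q\to1$ by \eqref{e:p1}. Together with \eqref{e:norm}, this gives
$$|\Psi_K(0)-\delta|^2\leqslant\lim_{n\to\infty}\|W_0-1\|_Q^2\leqslant\exp\Big(\sum_{k>J}\frac{\theta^k}k\Big)-1 .$$
So $\delta^2$ is at most the right side. Since $J$ is arbitrary, $\delta=0$. This proves {\bf Theorem~\ref{t:codim}}.

\subsection{Completion of the proof of Theorem~\ref{t:central}}

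Choose $\alpha>1/4$ and $0<\eta<1$ with $(1+\eta)\alpha<\frac14+\varepsilon$. Put $N=\lceil\alpha n^2\rceil$, and let $S$ be a set of $\lfloor\eta N\rfloor$ letters. Consider two subspaces in the $t_N$-dimensional space of multilinear trace forms on $M_n$.

The first is spanned by the forms $\tr_\sigma$ with $\sigma\in C$, that is, by the single traces. By Theorem~\ref{t:codim}, its codimension is $o(t_N)$.

The second is spanned by the forms $\tr_\sigma$ having a factor $\tr(x_i)$ with $i\in S$. Its orthogonal complement in $P\H$ is $V(\A)$, where $\A$ consists of the cycles of length $1$ on the letters of $S$. By Lemma~\ref{l:main}, the second subspace has dimension $(1-e^{-\eta/\theta}+o(1))t_N$.

For large $n$ the two subspaces therefore have a common nonzero element $\varphi$. It is a linear combination of single traces, it is not identically zero on $M_n$, and it vanishes whenever all $x_i$ with $i\in S$ are traceless.

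We pass from $\varphi$ to a central polynomial in the manner of Razmyslov \cite{R73}. Take a minimal subset $S'\subset S$ such that $\varphi$ vanishes whenever all $x_i$ with $i\in S'$ are traceless. It is nonempty; choose $j\in S'$. For each $i\in S'\setminus\{j\}$, replace $x_i$ by a commutator $[y_i,z_i]$ of new variables. Commutators span the traceless matrices, so by minimality the new form is still nonzero on $M_n$. It is a combination of single traces, so it can be written as $\tr(x_jf)$. Here $f$ is an ordinary multilinear polynomial in the other variables, and it is not an identity of $M_n$.

The form $\tr(x_jf)$ vanishes for every traceless $x_j$. Hence every value of $f$ is a scalar matrix, and $f$ is central. For large $n$ its degree is at most
$$N+|S|-2\leqslant\left(\tfrac14+\varepsilon\right)n^2 .$$
By the remark at the start of Section~\ref{s:traces}, there is a central polynomial of the same degree with integer coefficients. This proves the {\bf main Theorem~\ref{t:central}}.

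\section{Comments}

The proof is a dimension count. It produces no explicit polynomial, and we have not estimated the first $n$ for which Conjecture~\ref{conj} fails. An explicit central polynomial of degree below $n^2/2$ would be of interest.

The constant $1/4$ is the point at which a typical multilinear word of length $m$ becomes $(n+1)$-divisible. Below this point our count cannot work. Indeed, the single traces then span at most $m!$ dimensions out of about $(m+1)!$. This does not exclude exceptional central polynomials of lower degree, and we do not know whether $\mu(n)/n^2$ tends to $1/4$. Even a lower bound of order $n^2$ remains to be found.

Theorem~\ref{t:codim} describes all but a small proportion of the trace polynomials. The height in Shirshov's theorem and the nilpotency index for $x^n=0$ depend on the extreme cases, and the present argument gives no new estimate for either. The argument also uses a positive definite scalar product, so it does not apply in a fixed positive characteristic.

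\end{document}
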